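\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\preu}{\noindent{\sl Proof:~}}
\newcommand{\bull}{~$\diamond$\medskip}
\newcommand{\yp}{{\mathbb H}^3}
\newcommand{\cpi}{{\mathbb{CP}}^1}
\newcommand{\G}{\Gamma}
\newcommand{\cN}{{\cal N}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cU}{{\cal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\operatorname{St}}
\newcommand{\dev}{\operatorname{dev}}

\begin{document}
\title{Random $k$-surfaces are limits of closed ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a closed connected 3-manifold $N$ of curvature at most $-1$, and $k\in]0,1[$. A {\it $k$-surface} is a suitably complete immersed surface whose shape operator has determinant $k$. In \cite{gafa,la}, F.~Labourie organised the pointed $k$-surfaces of $N$ into a compact lamination $\cN$ which resembles a geodesic flow. In \cite{random} he proved that $\cN$ carries infinitely many mutually singular ergodic transversal measures of full support, provided the metric can be deformed in negative curvature to a hyperbolic one. This proviso has since become superfluous, thanks to geometrisation and to the global stability theorem of G.~Smith \cite{smith}.

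For the geodesic flow much more is true. K.~Sigmund \cite{sig} proved that {\it every} invariant measure is a limit of closed orbits, and that a {\it generic} one is ergodic and of full support. We prove both statements for $\cN$, for every metric and every $k$. The usual closing argument is not available: a large piece of a hyperbolic leaf has a boundary as large as its area.

The same construction lets us count the closed $k$-surfaces near a given measure. We obtain a variational formula for the growth of the number of all closed $k$-surfaces, ordered by the integral of their mean curvature. This problem was raised in \cite{la} and is described as open in \cite{als1,als2}. We also obtain equidistribution theorems of the kind asked for in \cite{random}.

Here is the plan.
\begin{itemize}
\item[\bf\ref{space}.] {\bf The lamination by $k$-surfaces.} Definitions, and the results we quote.
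\item[\bf\ref{resu}.] {\bf Transversal measures.} We state theorem \ref{main} and its two companions, and compare them with earlier work.
\item[\bf\ref{infinity}.] {\bf Leaves and the boundary at infinity.} We set up coordinates on the leaves and triangulate them with finitely many shapes.
\item[\bf\ref{model}.] {\bf A combinatorial model.} Every transversal measure is approximated by closed ramified surfaces with little ramification.
\item[\bf\ref{closing}.] {\bf From pseudo-leaves to closed leaves.} We remove the ramification and prove a shadowing property.
\item[\bf\ref{counting}.] {\bf Counting closed leaves.} An upper and a lower bound.
\item[\bf\ref{conclu}.] {\bf Conclusion.} The three theorems are deduced.
\end{itemize}

\section{The lamination by $k$-surfaces}\label{space}

\subsection{$k$-surfaces, tubes, leaves}

A {\it $k$-surface} is a connected cooriented immersed surface whose shape operator $B$ is positive definite with $\det B=k$, and whose lift to the unit bundle by the normal field is complete. A {\it tube} is the unit normal bundle of a complete geodesic. The space $\cN$ consists of pointed $k$-surfaces and tubes, taken up to coverings. Its topology is that of smooth convergence on compact sets of pointed immersions in the unit bundle. Moving the base point describes a {\it leaf}.

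\begin{theorem}[Labourie \cite{gafa,la}]\label{lam}
The space $\cN$ is a compact metrisable lamination. The tubes form a closed subset. The union of the compact leaves is dense.
\end{theorem}

By a {\it closed $k$-surface} we mean a compact leaf which is not a tube. Thus closed $k$-surfaces are connected, and their coverings are not counted as new ones.

A vector tangent to a leaf has a horizontal part $X$ and a vertical part $X'$. We have $X'=BX$ on a $k$-surface and $X\perp X'$ on a tube. We measure lengths and areas on leaves with the metric $g=|X+X'|$. It is within a factor $\sqrt2$ of the metric induced by the unit bundle, hence complete.

\subsection{Plateau problem and stability}

In a Hadamard manifold, following the normal ray to infinity defines the {\it Gauss-Minkowski map} $\Phi$. It is a local homeomorphism from each leaf to the sphere at infinity. The next statement completes results of \cite{la}; we need it only in $\yp$.

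\begin{theorem}[{Smith \cite[Theorem 1.2.2]{smith}}]\label{plateau}
Let $\phi$ be a local homeomorphism from a connected surface $U$ to $\partial_\infty\yp=\cpi$. If $\phi$ is a covering of the complement of at most two points, it is not the Gauss-Minkowski map of a $k$-surface. Otherwise, there is exactly one immersion of $U$ as a $k$-surface with Gauss-Minkowski map $\phi$.
\end{theorem}

\begin{theorem}[{Smith \cite[Theorem 1.1.1]{smith}}]\label{stab}
Consider two Hadamard 3-manifolds with bounded curvature at most $-1$. Every homeomorphism between their spheres at infinity lifts, through the maps $\Phi$, to a unique leaf preserving homeomorphism between their spaces of $k$-surfaces. It sends tubes to tubes.
\end{theorem}

\section{Transversal measures}\label{resu}

\subsection{Definitions}

Transversal measures are assumed to be holonomy invariant and finite on compact transversals. Such a measure $\mu$, multiplied by the area of the leaves, gives a finite measure $\hat\mu$ on $\cN$. We use the topology of weak convergence of $\hat\mu$. It is also that of vague convergence on the transversals of flow boxes, so it depends only on the lamination. A compact leaf $L$ defines a transversal measure $\delta_L$, for which $\hat\delta_L$ is the area of $L$.

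For a positive continuous function $f$ on $\cN$, put
$$
A_f(\mu)=\hat\mu(f),\qquad A_f(L)=A_f(\delta_L),\qquad \cT_f=\{\mu\ /\ A_f(\mu)=1\},\qquad \cT=\cT_1 .
$$
Transversal measures form a closed cone which is a lattice. Hence $\cT$ is a compact metrisable Choquet simplex, and its extreme points are the ergodic measures. Rescaling identifies the sets $\cT_f$ with each other.

The main example is the {\it $H$-area} of \cite{random}, called energy in \cite{als2}: the integral of $H=\frac12\operatorname{tr}B$ against the area induced by $N$. Let $J$ be the density of the latter area with respect to that of $g$. It is continuous on $\cN$, equal to $(1+2H+k)^{-1}$ on $k$-surfaces and to $0$ on tubes. The $H$-area is $A_f$ for the positive continuous function $f=\frac12(1-(1+k)J)$.

Let finally $-2\pi\kappa$ be the curvature of $g$, and set $\chi(\mu)=-\hat\mu(\kappa)$. This {\it Euler characteristic} is continuous and linear, and $\chi(\delta_L)=\chi(L)$.

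\subsection{Main theorems}

\begin{theorem}\label{main}
Let $N$ be a closed 3-manifold of curvature at most $-1$, and let $k\in]0,1[$.
\begin{itemize}
\item[$(i)$] Every transversal measure on $\cN$ is a limit of measures $t_n\delta_{L_n}$, where $t_n>0$ and $L_n$ is a single closed $k$-surface.
\item[$(ii)$] The measures which are ergodic, have full support, and give no mass to tubes or to compact leaves form a dense $G_\delta$ subset of $\cT$.
\end{itemize}
\end{theorem}

In particular $\cT$ is the Poulsen simplex, the only nontrivial metrisable simplex with dense extreme points \cite{los}. Every nonempty open subset of $\cT$ contains a continuum of mutually singular ergodic measures of full support.

For $\cU\subset\cT_f$, let $n_f(A,\cU)$ be the number of closed $k$-surfaces $L$ such that $A_f(L)\leq A$ and $\delta_L/A_f(L)\in\cU$. Write $n_f(A)=n_f(A,\cT_f)$.

\begin{theorem}\label{count}
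Assume moreover that $N$ is orientable. For every positive continuous $f$ and every nonempty open set $\cU\subset\cT_f$,
$$
\lim_{A\to\infty}\frac{\log n_f(A,\cU)}{A\log A}=\sup_{\cU}\,(-\chi).
$$
In particular $\log n_f(A)\sim h_f\,A\log A$, where $h_f=\max_{\cT_f}(-\chi)>0$.
\end{theorem}

Let $\cF_f$ be the face of $\cT_f$ on which $-\chi=h_f$. Consider the averages over closed $k$-surfaces
$$
\mu_{f,A}=\frac1{n_f(A)}\sum_{A_f(L)\leq A}\frac{\delta_L}{A_f(L)} .
$$

\begin{theorem}\label{equi}
Assume that $N$ is orientable, and let $A\to\infty$.
\begin{itemize}
\item[$(i)$] For every $f$, all limit points of $\mu_{f,A}$ lie in $\cF_f$.
\item[$(ii)$] Every ergodic measure not carried by tubes is, up to a factor, the limit of $\mu_{f,A}$ for some $f$.
\item[$(iii)$] For $f$ in a dense $G_\delta$ set of positive continuous functions, $\mu_{f,A}$ converges to an ergodic measure of full support.
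\item[$(iv)$] If $N$ is hyperbolic and $A_f$ is the $H$-area, then $h_f=\frac{1-k}{2\pi\sqrt k}$, and all limit points are carried by the surfaces equidistant to totally geodesic planes. If $N$ has no closed immersed totally geodesic surface, $\mu_{f,A}$ converges to the Haar measure on these surfaces.
\end{itemize}
\end{theorem}

\subsection{First remarks}

\subsubsection{Reduction to constant curvature}\label{reduc}
If $N$ is orientable, it carries a hyperbolic metric by Perelman's geometrisation theorem. Apply theorem \ref{stab} to the equivariant homeomorphism between the two spheres at infinity. By uniqueness the lift is equivariant. So the laminations of the two metrics are isomorphic, with the same tubes, compact leaves and transversal measures.

If $N$ is not orientable, the lamination of its orientation cover is a double cover of $\cN$. Every transversal measure on $\cN$ is the image of half its lift, and closed $k$-surfaces cover closed $k$-surfaces. It is therefore enough to prove theorem \ref{main} $(i)$ for oriented hyperbolic manifolds.

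\subsubsection{Earlier work}
Approximation by closed surfaces was known on the finite dimensional sublamination of planes, where Ratner's theorem classifies the measures. It comes from the surfaces of Kahn and Markovi\'c, through work of Labourie \cite{bourbaki}, Lowe and Neves \cite{ln} and Al~Assal \cite{assal}; see \cite{als1} for $k$-surfaces. Alvarez, Lowe and Smith count quasi-Fuchsian $k$-surfaces by area \cite{als1}, and asymptotically Fuchsian ones by energy \cite{als2}. Kahn, Markovi\'c and Smilga \cite{kms} study averages of nearly Fuchsian minimal surfaces, and already use the fact that the genus governs the count.

These works deal with incompressible surfaces. Ours are compressible, and our theorems do not imply theirs.

\subsection{Strategy of proof}

We cut the leaves into triangles of finitely many types. A transversal measure solves the linear equations which say that the sides can be matched, and a nearby rational solution gives a closed surface, ramified at its vertices. By regluing along a forest we push the ramification to a sparse set of vertices. This step adapts ideas from the theory of sofic approximations: matching equations as in Bowen \cite{bowen} and Elek and Lippner \cite{el}, and the reduction of planar objects to trees as in Angel, Hutchcroft, Nachmias and Ray \cite{ahnr} and Ishikura \cite{ishi}.

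Next we cancel the ramification points in pairs, by a ramified version of the classical connected sum of M\"obius structures. The Plateau problem then yields a closed $k$-surface. Its solution depends on the data in a nonlocal way, so we must show that it stays near the pieces we started from. For this we compare both with the Poincar\'e metrics of round discs, in the spirit of Kulkarni and Pinkall \cite{kp}.

\subsection{Comments and questions}

By theorem \ref{equi} $(ii)$, the ergodic measures of \cite{random} can all be obtained by averaging closed leaves. By $(iv)$, ordering by $H$-area in a hyperbolic manifold does not give a measure of full support in $\cN$.

We do not decide whether $\mu_{f,A}$ converges when $\cF_f$ has more than one point. This happens for the $H$-area of a hyperbolic manifold containing a closed totally geodesic surface. It seems to require finer asymptotics, as do the conjectures of \cite{kms}.

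\section{Leaves and the boundary at infinity}\label{infinity}

In sections \ref{infinity} to \ref{counting}, $N=\yp/\G$ with $\G\subset PSL(2,\mathbb C)$. Let $\cM$ be the space of pointed $k$-surfaces and tubes of $\yp$, so that $\cN=\cM/\G$. Choose a distance on $\cN$. Adding the distance between base points in $\yp$ gives a proper $\G$-invariant distance $d$ on $\cM$.

\subsection{Coordinates}

We view $\yp$ in Minkowski space and $\cpi$ as the set of rays of the light cone. A vector $w$ of the cone defines a norm on the tangent plane to $\cpi$ at $[w]$, proportional to $w$. Conformal metrics, always written as length elements, are thus sections of the cone. A round disc is a set $D=\{\langle n,\cdot\rangle>0\}$ with $\langle n,n\rangle=1$. Its Poincar\'e metric $\rho_D$ is the section $\langle n,\cdot\rangle=1$.

A point $x\in\cM$ has a position $p$ and a normal vector $\nu$. Set $w(x)=p+\nu$ and $w^-(x)=p-\nu$. Then $\Phi=[w]$ and $g=|dw|$, so $g$ is the conformal metric given by $w$. In particular
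\begin{equation}\label{ratio}
g/\rho_D=\langle n,w\rangle,\qquad\text{and}\qquad w(x)/w(x')\leq e^{d(x,x')}\ \text{ if }\ \Phi(x)=\Phi(x').
\end{equation}
For $z$ in the Euclidean plane $E_x=\{p,\nu\}^\perp$, put
$$
\xi_x(z)=w(x)+z+\tfrac14|z|^2w^-(x).
$$
This is a light vector, and $z$ is a stereographic coordinate centred at $\Phi(x)$. Let $D(x,r)\subset\cpi$ be the round disc $|z|<r$.

By compactness of $\cN$, there is $r_0\in]0,1]$ such that the restriction of $\Phi$ to the leaf of any $x$ has an inverse branch $\xi\mapsto x\cdot\xi$ on $D(x,r_0)$ through $x$. It depends continuously on $x$, with all its derivatives. Write $P(x,r)=x\cdot D(x,r)$, and define $\varphi_x$ by
$$
w(x\cdot[\xi_x(z)])=e^{\varphi_x(z)}\xi_x(z),\qquad\text{that is,}\qquad g=e^{\varphi_x}|dz| .
$$
We have $\varphi_x(0)=0$, and we take $r_0$ so small that $|\varphi_x|\leq\log2$.

The hypothesis $k<1$ enters our estimates through the next lemma.

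\begin{lemma}\label{grow}
After decreasing $r_0$, there is $a\in]0,1]$ with the following property. Let $0<r\leq r_0$ and $x\in\cM$. Let $D$ be a round disc containing $\Phi(x)$, and $u=g/\rho_D$. If $u(x)\geq a^{-1/2}$, then $\Phi(x)$ is joined inside $D\cap D(x,r)$ to a point $\xi$ such that
$$
u(x\cdot\xi)\geq e^{ar^2/8}\,u(x).
$$
\end{lemma}

\preu We have $e^{\varphi_x}=-\frac12\langle w,w^-(x)\rangle$. At $x$ the differential of $w$ takes values in $E_x$, so $d\varphi_x(0)=0$. Follow a $k$-surface from $x$, with unit speed in $\yp$, in a principal direction of curvature $\lambda\leq\sqrt k$. At $x$ we have $|z'|=1+\lambda$, and $w''=(1+\lambda)(p-\lambda\nu)$ modulo $E_x$. So the second derivative of $\varphi_x$ along the corresponding unit vector $t\in E_x$ is
$$
\frac{1-\lambda}{2(1+\lambda)}\geq\frac{1-\sqrt k}{2(1+\sqrt k)}=:4a .
$$
On a tube the same holds along the axis, with $\lambda=0$. Third derivatives are uniformly bounded. Hence, for $r_0$ small, $\varphi_x(st)\geq as^2$ whenever $|s|<r_0$.

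Let $n$ define $D$, let $n_0$ be its projection to $E_x$, and put $u_0=u(x)$. Choose the sign of $t$ so that $\langle n,t\rangle\geq0$. From $1=\langle n,n\rangle=|n_0|^2-u_0\langle n,w^-(x)\rangle$ we get $\langle n,w^-(x)\rangle\geq-1/u_0\geq-au_0$. Thus, for $0\leq s\leq r/2$,
$$
\langle n,e^{\varphi_x(st)}\xi_x(st)\rangle\geq e^{as^2}\big(1-\tfrac14as^2\big)u_0\geq e^{as^2/2}u_0 .
$$
This is positive, so the segment stays in $D$. Take $\xi$ at $s=r/2$.\bull

\subsection{$\G$-surfaces}\label{gsurf}

A {\it $\G$-surface} is a surface with charts in $\cpi$ whose transition maps are locally in $\G$. Its universal cover has a developing map $\dev$. The leaves of $\cN$ are $\G$-surfaces, with charts given by $\Phi$. Theorem \ref{plateau} has two consequences.

\begin{itemize}
\item[(U)] Let $x,x'\in\cM$. If a homeomorphism between the pointed universal covers of their leaves commutes with $\Phi$, then $x=x'$. Indeed a tube is recognised by the fact that $\Phi$ covers the complement of two points, and it is determined by these points.
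\item[(E)] Let $Z$ be a closed connected $\G$-surface with $\chi(Z)<0$. There is a unique covering $\sigma$ from $\tilde Z$ onto a $k$-surface leaf of $\cM$ with $\Phi\circ\sigma=\dev$. Indeed $\tilde Z$ is conformally a disc, which excludes the exceptional cases. By uniqueness $\sigma$ is equivariant. It induces a finite covering, still called $\sigma$, from $Z$ onto a closed $k$-surface.
\end{itemize}

\subsection{Triangulating the leaves}\label{triang}

In our triangulations closed triangles are embedded, but two of them may share several sides or vertices. The open star of a vertex $x$ is denoted by $\St(x)$.

\begin{proposition}\label{tri}
There exist a Borel triangulation of the leaves of $\cN$, a compact set $K\subset\cM$, and finitely many piecewise smooth triangles in $\cpi$, the {\em models}, with the following properties. Each triangle has a {\em preferred lift}, contained in $K$, which $\Phi$ maps homeomorphically onto a model, vertices to vertices. The closed star of each vertex $x$ of $\cM$ lies in $P(x,r_0)$.
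\end{proposition}

\preu Consider flow boxes $T\cdot D$, where $D$ is a small round disc and $T$ is a small open subset of a fibre of $\Phi$ over a point of $D$. Choose finitely many boxes $T_i\cdot D_i$ whose closures are compact and inject in $\cN$, and whose images cover $\cN$. Take them so small that a closed plaque through any point $x$ lies in $P(x,r_0)$. Let $K$ be the union of their closures, and let $\G_0$ be the finite set of $\gamma$ such that $\gamma K$ meets $K$. Mark two points on each $\partial D_i$.

On a leaf of $\cN$, the boundaries of the plaques form a locally finite family of circles, because the plaques of one box are disjoint and have area bounded below. Their union is a graph without loops, whose vertices are the marked points and the points common to two distinct circles. A component of its complement meets a plaque, hence lies in it. Use the first box for which this happens to lift the component to $K$ and project it to $D_i$.

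The image is bounded by arcs of the circles $\gamma\partial D_j$ with $\gamma\in\G_0$, and its vertices belong to a finite set. So only finitely many pictures occur. Triangulate each picture once and for all: add arcs between vertices until it is simply connected, then cone from an interior point.\bull

If two triangles are adjacent along an edge, a unique {\it gluing element} in $\G_0$ moves the preferred lift of the second next to that of the first along this edge. The triangulation, the models and the gluing elements determine the $\G$-structure of a leaf, hence the leaf by (U). In particular there are only countably many compact leaves.

Divide each model into three closed pieces with overlaps of measure zero, each piece being a neighbourhood of one vertex and missing the opposite side. The pieces around a vertex $x$ form a compact neighbourhood $Q(x)\subset\St(x)$ of $x$. For vertices $x\in K$, the images under $\Phi$ of the triangulated stars form a finite family. Hence degrees are bounded, and we can fix $r_1>0$ and $0<r<r_1/10$ such that, for every vertex $x$,
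\begin{equation}\label{radii}
P(x,4r_1)\subset Q(x),\qquad P(x',r)\subset\St(x)\ \text{ for all }x'\in Q(x).
\end{equation}
From now on, $\eps\geq0$ is smaller than $\log2$, than $ar^2/16$, and than half the length of the shortest closed geodesic of $N$. The letter $C$ denotes constants depending only on $\G$, $k$ and the choices fixed once and for all.

\section{A combinatorial model}\label{model}

\subsection{Pseudo-leaves and main result}

An {\it $\eps$-pseudo-leaf} is a closed oriented triangulated surface $Y$, possibly disconnected, with the following data. For each vertex $v$ we are given a vertex $x_v\in K$ and an orientation preserving covering $j_v:\St(v)\to\St(x_v)$ of degree $m(v)$, sending $v$ to $x_v$ and ramified at most there. We require that
\begin{itemize}
\item[$(a)$] near each point of $\St(v)\cap\St(v')$, there is $\gamma\in\G$ such that $\Phi j_v=\gamma\Phi j_{v'}$ and $d(j_v,\gamma j_{v'})\leq\eps$;
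\item[$(b)$] the sets $Q(v)=j_v^{-1}Q(x_v)$ cover $Y$, with overlaps of measure zero.
\end{itemize}
For instance, a finite cover of a compact leaf is a $0$-pseudo-leaf. We denote by $[Y]$ the image in $\cN$ of the measure $\sum_v m(v)\,\mathrm{area}|_{Q(x_v)}$.

A {\it pairing} of $Y$ is a set $S$ of vertices, containing all those with $m(v)>1$, divided into pairs $\{v,v'\}$ with $m(v)=m(v')$. It defines a graph whose vertices are the components of $Y$ and whose edges are the pairs. We require this graph to be connected with no separating edge, and $\#S>\chi(Y)$. The {\it defect} of the pairing is
$$
b=\sum_{v\in S}m(v).
$$

\begin{proposition}\label{pseudo}
For every transversal measure $\mu\neq0$, there exist $\eps_n$-pseudo-leaves $Y_n$ with pairings of defect $b_n$, and numbers $M_n>0$, such that
$$
\eps_n\to0,\qquad b_n/M_n\to0,\qquad [Y_n]/M_n\to\hat\mu .
$$
\end{proposition}

\subsection{Proof of proposition \ref{pseudo}}

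Write $\mu=\mu'+\sum c_i\delta_{L_i}$, where $\mu'$ is carried by the noncompact leaves. Until paragraph \ref{endpseudo} we consider only these leaves. Let $V$ be the set of their vertices. It is a Borel transversal of finite measure, and sets of edges or triangles are measured in the same way. Fix $\eps>0$ and an integer $R\geq1$.

\subsubsection{Roots}
A Borel graph of bounded degree has a Borel maximal independent set, and a proper Borel colouring with finitely many colours \cite{kst}. So we can choose a Borel set $V_0\subset V$ of {\it roots}, maximal among the sets whose points are at mutual graph distance greater than $2R$. The balls of radius $R$ around the roots are disjoint. Each has at least $R$ vertices, since the leaves are not compact. By invariance,
\begin{equation}\label{sparse}
\mu'(V_0)\leq\mu'(V)/R .
\end{equation}
The {\it depth} of a vertex is its distance to $V_0$; it is at most $2R$. At each vertex choose an {\it initial edge}, leading to a vertex of smaller depth unless we are at a root. Number the half-edges at the vertex counterclockwise, the initial one having number $0$. Give each vertex a {\it mark} from a finite set, so that adjacent vertices have different marks. All these choices are Borel.

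\subsubsection{Types}
Divide the triangles into finitely many Borel classes, or {\it colours}, as follows: two triangles of the same colour have the same model, and points of their preferred lifts with the same image under $\Phi$ are $\eps$-close. The colour of a corner is that of its triangle together with the corresponding vertex of the model.

The gluing element across an edge depends only on the colours of the two triangles and on the sides involved. Indeed, two candidates send some point to points at distance at most $2\eps$, so they coincide.

We now define {\it types}, for vertices by induction on the depth.
\begin{itemize}
\item[-] The type $\beta$ of a vertex consists of its depth, its mark, the ordered list of the colours of its corners and, if it is not a root, the type of the far half of its initial edge.
\item[-] The type of a half-edge is $(\beta,i)$, where $\beta$ is the type of its vertex and $i$ is its number.
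\item[-] The type $\tau$ of an oriented edge is the ordered pair of the types of its halves. The reversed type $\bar\tau$ differs from $\tau$, because of the marks.
\item[-] The type $\theta$ of a triangle consists of its colour and of the type of each of its three sides, oriented counterclockwise.
\end{itemize}
There are finitely many types. We keep only those which occur.

\subsubsection{Matching}
Let $\alpha_\theta$ be the $\mu'$-measure of the set of triangles of type $\theta$, and let $c(\theta,\tau)$ be the number of sides of type $\tau$ in $\theta$. Reversing edges preserves the measure, so
$$
\sum_\theta c(\theta,\tau)\alpha_\theta=\sum_\theta c(\theta,\bar\tau)\alpha_\theta\qquad\text{for all }\tau .
$$
This system has integer coefficients. Hence it has solutions $(n_\theta)$ in nonnegative integers such that $(n_\theta/M)$ is as close as we wish to $(\alpha_\theta)$, for some integer $M$.

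For each $\theta$ take $n_\theta$ copies of its model. Match the sides of type $\tau$ with those of type $\bar\tau$ in any way, and glue them by the gluing elements. We get a closed oriented triangulated surface $Y'$; the marks ensure that each triangle has three distinct vertices.

The two half-edges of any corner have types $(\beta,i)$ and $(\beta,i+1)$, with $i$ taken modulo the degree. So each vertex $v$ of $Y'$ has a type $\beta$, and the corners around $v$ repeat the list of $\beta$ a whole number $m(v)$ of times. Put
$$
m_\beta=\sum_{v\text{ of type }\beta}m(v).
$$
This is the number of half-edges of type $(\beta,0)$. It is a linear function of $(n_\theta)$, independent of the matching. The value of this function at $(\alpha_\theta)$ is the measure of the set $V_\beta$ of vertices of type $\beta$. Therefore $m_\beta/M$ is as close as we wish to $\mu'(V_\beta)$.

\subsubsection{Pushing the ramification to the roots}

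\begin{lemma}\label{push}
The matching can be chosen so that $m(v)=1$ for every vertex of positive depth.
\end{lemma}

\preu Let $v$ have type $\beta$, positive depth and $m=m(v)>1$. The $m$ edges leaving $v$ through a half-edge of type $(\beta,0)$ all have the same type, because $\beta$ records the type of the far half. Cut along them. A neighbourhood of $v$ falls into $m$ sectors, each bounded by two sides of reversed types. Glue these two sides together in each sector.

This is a new matching, in which $v$ is replaced by $m$ vertices of multiplicity one. The only other vertices affected are the far ends of the edges we cut, and they have smaller depth. We conclude by treating the vertices in order of decreasing depth.\bull

\subsubsection{The pseudo-leaf}
For each $\beta$ choose a vertex of type $\beta$ and a lift $x_\beta\in K$. If $v$ has type $\beta$, set $x_v=x_\beta$. Let $j_v$ send each corner at $v$ to the corner with the same number at $x_\beta$, by identifying both triangles with their common model. The gluing elements agree, so $j_v$ is a ramified covering of degree $m(v)$.

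On a triangle with vertices $v$ and $v'$ we have $j_v=\gamma_v\iota$ and $j_{v'}=\gamma_{v'}\iota'$. Here $\gamma_v,\gamma_{v'}\in\G$, and $\iota,\iota'$ are the inverses of $\Phi$ from the model to the preferred lifts of two triangles of the same colour. So $(a)$ holds with $\gamma=\gamma_v\gamma_{v'}^{-1}$. When we cross an edge joining $v$ to $v'$, both $\gamma_v$ and $\gamma_{v'}$ are multiplied on the right by the gluing element, and $\gamma$ does not change. Property $(b)$ holds because the pieces were chosen in the models. Thus $Y'$ is an $\eps$-pseudo-leaf.

As measures on $\cN$,
$$
[Y']=\sum_\beta m_\beta\,\mathrm{area}|_{Q(x_\beta)},\qquad
\hat\mu'=\sum_\beta\int_{V_\beta}\mathrm{area}|_{Q(x)}\,d\mu'(x).
$$
For $x\in V_\beta$, the models identify $Q(x)$ with $Q(x_\beta)$. This moves points by at most $\eps$ and, by (\ref{ratio}), changes areas by a factor at most $e^{2\eps}$. Take $\eps$ small and $R$ large, and then $(n_\theta/M)$ close to $(\alpha_\theta)$. Then $[Y']/M$ is as close as we wish to $\hat\mu'$. By (\ref{sparse}), the sum of the $m(v)/M$ over the vertices of depth zero is as small as we wish.

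\subsubsection{Compact leaves and pairing}\label{endpseudo}
Approximate $\sum c_i\delta_{L_i}$ by a finite sum $\sum c'_i\delta_{L_i}$ with positive rational coefficients. Multiply $M$ and the $n_\theta$ by a large integer, so that the $Mc_i'$ are integers. No leaf is a sphere, so $L_i$ has a connected cover of degree $Mc'_i$. Let $Y''$ be the disjoint union of $Y'$ and of these covers.

Call {\it special} the vertices of depth zero of $Y'$, and one vertex in each cover. Their total multiplicity $b''$ is as small as we wish compared with $M$. By lemma \ref{push} they include all ramified vertices. Every component contains a special vertex, as we see by following initial edges. It also contains two vertices which are not special, namely the other vertices of a triangle at a special one.

Let $Y$ consist of two copies of $Y''$. Pair each special vertex with its twin. Then order the components of $Y$ cyclically, and pair a nonspecial vertex of each with a nonspecial vertex of the next, using no vertex twice. The graph of this pairing has a cycle through all its vertices, so it is connected without separating edge. There are more pairs than components, so $\#S>\chi(Y)$. The defect is at most $6b''$, and $[Y]/2M$ is close to $\hat\mu$.\bull

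\section{From pseudo-leaves to closed leaves}\label{closing}

Let $Y$ be an $\eps$-pseudo-leaf with a pairing $S$ of defect $b$. By $(a)$, the maps $\Phi j_v$ define a $\G$-structure away from the ramified vertices.

\subsection{Necks and main result}

The pairs of fixed points of elements of $\G$ are dense in $\cpi\times\cpi$. Hence, for $x,x'\in K$, a high power $\gamma$ of a suitable element satisfies
$$
D(x,r_1)\cup D(\gamma x',r_1)=\cpi .
$$
This condition is open in $(x,x')$. So $\gamma$ can be taken in a finite set, which we fix once and for all.

For each pair $\{v,v'\}$, of multiplicity $m$, choose such a $\gamma$ for $(x_v,x_{v'})$, and consider the annuli
$$
\Omega_i=D(x_v,ir_1)\cap D(\gamma x_{v'},ir_1),\qquad i=1,2,3 .
$$
Remove from $Y$ the open discs $j_v^{-1}P(x_v,r_1)$ and $j_{v'}^{-1}P(x_{v'},r_1)$. The maps $\Phi j_v$ and $\gamma\Phi j_{v'}$ send the two new boundary circles with degree $m$ onto the two boundary circles of $\Omega_1$, and send their collars outside $\Omega_1$. We can therefore glue in the connected $m$-fold cover of $\overline\Omega_1$, and the $\G$-structure extends. By $(b)$ and (\ref{radii}), these operations take place in disjoint discs.

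Call $Z$ the resulting closed $\G$-surface, and $Z^0\subset Z$ what remains of $Y$. The surface $Z$ is connected and $\chi(Z)=\chi(Y)-\#S<0$. For each pair it contains $m$-fold covers $\hat\Omega_1\subset\hat\Omega_2\subset\hat\Omega_3$ of the three annuli, and {\it these do not separate $Z$}. We call $\hat\Omega_2$ a {\it neck}, and denote by $W$ the union of the necks. Tildes denote preimages in the universal cover $\tilde Z$.

We have two equivariant maps to $\cM$ which lift $\dev$. The first is $\sigma:\tilde Z\to\cM$, given by (E). The second, $\psi:\tilde Z^0\to\cM$, is only Borel. For $y\in Y$ let $v$ be the first vertex, in some fixed order, such that $y\in Q(v)$. If $y\in Z^0$, then near a lift $\tilde y$ we have $\dev=\gamma\Phi j_v$ for a unique $\gamma\in\G$, and we set $\psi(\tilde y)=\gamma j_v(y)$. The function $d(\psi,\sigma)$ descends to $Z^0$. We give $Y$ the metric equal to $j_v^*g$ at $y$, and $Z$ the metric $g_\sigma=\sigma^*g$.

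\begin{proposition}[shadowing]\label{shadow}
\begin{itemize}
\item[$(i)$] We have $d(\psi,\sigma)\leq C$ on $Z\setminus W$.
\item[$(ii)$] For every $\eta>0$ there are $\eps(\eta)>0$ and $C(\eta)$, independent of $Y$ and of the pairing, with the following property. If $\eps\leq\eps(\eta)$, then $d(\psi,\sigma)\leq\eta$ on a Borel set $G\subset Z\setminus W$ such that $Y\setminus G$ and $Z\setminus G$ have area at most $C(\eta)\,b$.
\end{itemize}
\end{proposition}

On $G$ the two area elements differ by a factor at most $e^{2\eta}$, by (\ref{ratio}). Since continuous functions on $\cN$ are uniformly continuous, we deduce:

\begin{coro}\label{limit}
Let $Y_n$, $M_n$ and $\mu$ satisfy the conclusion of proposition \ref{pseudo}. Let $L_n$ be the closed $k$-surface covered by $Z_n$, and $q_n$ the degree of this covering. Then $q_n\delta_{L_n}/M_n\to\mu$.
\end{coro}

\subsection{Proof of proposition \ref{shadow}}

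A {\it branch} will be a continuous right inverse $s:D\to\tilde Z$ of $\dev$, defined on a round disc. Two branches which agree at a point agree along any path from that point in their common domain.

\subsubsection{Local structure}
Let $g_\psi$ be the Borel conformal metric on $Z$ equal to that of $Y$ on $Z^0$, and to the pullback of a fixed spherical metric $\rho_0$ on each $\hat\Omega_1$. The points $x_v$ and $\gamma x_{v'}$ range in a compact set. Hence $g_\psi$ is within a factor $C$ of $\rho_0$ on the necks. For the same reason, there is a uniform $c>0$ such that $\Omega_3$ contains the spherical disc of radius $c$ around each point of $\Omega_2$. In particular, the two discs complementary to $\Omega_3$ are at distance at least $c$.

Through each $y\in\tilde Z\setminus\tilde W$ passes a branch $s_y:D(\psi(y),r)\to\tilde Z^0$ such that
\begin{equation}\label{local}
d\big(\psi(s_y(\xi)),\,\psi(y)\cdot\xi\big)\leq\eps .
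\end{equation}
To see this, work in $Y$, with $y\in Q(v)$. By (\ref{radii}), $P(j_v(y),r)\subset\St(x_v)$. The metrics $j_{v'}^*g$ agree up to a factor $2$ wherever two of them are defined. So the radii of this disc lift from $y$ to paths of length at most $4r$ in any of these metrics. To reach a removed disc from outside $W$ takes length at least $r_1/2>4r$. Hence the disc lifts to $Z^0$, and (\ref{local}) follows from $(a)$.

\subsubsection{The two metrics are comparable}

\begin{lemma}\label{compare}
Both metrics $g_*=g_\psi$ and $g_*=g_\sigma$ have the following properties.
\begin{itemize}
\item[(1)] Through each point $y$ passes a branch, defined on a disc $D$, with $\rho_D\leq Cg_*$ at $y$.
\item[(2)] For every branch $s:D\to\tilde Z$, we have $s^*g_*\leq C\rho_D$.
\end{itemize}
Consequently $C_1^{-1}g_\sigma\leq g_\psi\leq C_1g_\sigma$ for a uniform constant $C_1$.
\end{lemma}

\preu The last assertion follows from (1) for one metric and (2) for the other. We treat $g_\psi$. The proof for $g_\sigma$ is the same without necks, since $\sigma$ satisfies (\ref{local}) everywhere with $\eps=0$.

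Outside $\tilde W$, the branch $s_y$ gives (1) with the constant $2/r$. In a neck, use the spherical disc of radius $c$.

For (2), put $u=s^*g_\psi/\rho_D$, and first suppose $s(\xi)\in\tilde W$. After composing with an element of $\G$, we may assume that $\dev$ is given near $s(\xi)$ by the covering $\hat\Omega_3\to\Omega_3$. Since $\hat\Omega_3$ does not separate, its fundamental group injects in that of $Z$. So the component of its preimage containing $s(\xi)$ is, through $\dev$, the universal cover of $\Omega_3$.

Assume that the closed disc $\cpi\setminus D$ has diameter less than $c$. It then meets at most one of the discs complementary to $\Omega_3$. So $D\cap\Omega_3$ is connected and contains a loop at $\xi$ which is essential in $\Omega_3$. The branch $s$ lifts this loop to a closed loop, which is impossible. The diameter is therefore at least $c$. This gives $\rho_0\leq C\rho_D$, and $u(\xi)\leq C_2$ for a uniform $C_2$.

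Now consider any branch. By exhausting $D$ with smaller discs, we may assume that $s$ extends to a neighbourhood of $\overline D$. Then $U=\sup u$ is finite. Suppose $U>\max(C_2,a^{-1/2})$, and choose $\xi$ with
$$
u(\xi)>\max\big(C_2,\ a^{-1/2},\ e^{-ar^2/16}U\big).
$$
The point $y=s(\xi)$ is not in $\tilde W$. Lemma \ref{grow}, applied at $\psi(y)$, gives a path in $D\cap D(\psi(y),r)$ from $\xi$ to some $\xi'$. Along this path $s=s_y$. By (\ref{local}) and (\ref{ratio}),
$$
u(\xi')\geq e^{-\eps}e^{ar^2/8}u(\xi)>U,
$$
a contradiction.\bull

\subsubsection{Bounded distance}
Let $y\notin\tilde W$, $x=\psi(y)$, $x'=\sigma(y)$ and $r'=r/20C_1$. Lift the radii of $P(x',r')$ from $y$ through the covering $\sigma$. The lifts have $g_\sigma$-length at most $2r'$, hence $g_\psi$-length at most $r/10$. A path from $y$ needs $g_\psi$-length at least $r/8$ to leave $s_y(D(x,r/2))$. Therefore
\begin{equation}\label{both}
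D(x',r')\subset D(x,r/2),\qquad \sigma(s_y(\xi))=x'\cdot\xi\ \text{ for }\xi\in D(x',r').
\end{equation}
Translate by $\G$ so that $x\in K$. For $\xi\in D(x',r')$, lemma \ref{compare} and (\ref{local}) show that $w(x'\cdot\xi)$ is a bounded multiple of $w(x\cdot\xi)$. So the vectors $\xi_{x'}(z)$ with $|z|<r'$ lie in a fixed bounded subset of Minkowski space. Now
$$
\xi_{x'}(0)=w(x'),\qquad \xi_{x'}(z)+\xi_{x'}(-z)=2w(x')+\tfrac12|z|^2w^-(x').
$$
Taking $|z|=r'/2$, we see that the position $\frac12(w(x')+w^-(x'))$ of $x'$ is bounded. This proves $(i)$.

\subsubsection{Small distance}

\begin{lemma}\label{small}
For every $\eta>0$ there are $\eps(\eta)>0$ and $R(\eta)>0$ such that, if $\eps\leq\eps(\eta)$, then $d(\psi,\sigma)\leq\eta$ at all points whose $g_\sigma$-distance to $W$ is at least $R(\eta)$.
\end{lemma}

\preu Consider any sequence of paired $\eps_n$-pseudo-leaves with $\eps_n\to0$. Let ${\cal P}\subset\cM\times\cM$ be the set of limit points of sequences $(\gamma_n\psi_n(y_n),\gamma_n\sigma_n(y_n))$, where $\gamma_n\in\G$ and the distance from $y_n$ to the necks tends to infinity. By $(i)$ and cocompactness, it suffices to show that $\cal P$ lies in the diagonal.

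Let $(x,x')\in\cal P$. Then $\Phi(x)=\Phi(x')$, and $w(x)/w(x')\in[C_1^{-1},C_1]$. Moving $y_n$ along the branch $s_{y_n}$, we get from (\ref{local}) and (\ref{both}) that
\begin{equation}\label{stable}
(x\cdot\xi,\ x'\cdot\xi)\in{\cal P}\qquad\text{for all }\xi\in D(x',r').
\end{equation}
Let $L$ and $L'$ be the pointed universal covers of the leaves of $x$ and $x'$. Let $X$ be the component of the base point in
$$
\{(l,l')\in L\times L'\ /\ \Phi(l)=\Phi(l')\}.
$$
It is a surface, and both projections are local diffeomorphisms. Give $X$ the metric pulled back from $L'$. By (\ref{stable}), if a point of $X$ has its image in $\cal P$, then the closed ball of radius $r'/4$ around it is compact and also has its image in $\cal P$. Hence all of $X$ maps into $\cal P$, and $X$ is complete.

The metric pulled back from $L$ is within a factor $C_1$ of this one, so it is complete too. Both projections are thus coverings, hence homeomorphisms. By (U), $x=x'$.\bull

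\subsubsection{End of the proof}
Let $G$ be the set of points at $g_\sigma$-distance at least $R(\eta)$ from $W$. A neck of multiplicity $m$ is covered by at most $Cm$ lifts of spherical discs of radius $c/2$ centred in $\Omega_2$. These lifts have $g_\sigma$-diameter at most $C$, by lemma \ref{compare} (2) applied to the discs of radius $c$. So $Z\setminus G$ is covered by $Cb$ balls of radius $R(\eta)+C$. The curvature of $g$ is bounded, so the area of $Z\setminus G$ is at most $C(\eta)b$.

The set $Y\setminus G$ consists of the discs $j_v^{-1}P(x_v,2r_1)$ for $v\in S$, of total area at most $Cb$, and of a subset of $Z\setminus G$ on which $g_\psi\leq C_1g_\sigma$. This proves $(ii)$.\bull

\section{Counting closed leaves}\label{counting}

We follow the scheme of Kahn and Markovi\'c \cite{km}: triangulations give the upper bound, and finite covers give the lower bound. Since all covers of a leaf define the same leaf, we must also modify the covers and then tell the results apart.

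\subsection{Upper bound}

\begin{proposition}\label{upper}
For $A\geq1$ and $p\geq0$, there are at most $C^A(CA)^{2p}$ closed $k$-surfaces of area at most $A$ and genus at most $p$.
\end{proposition}

\preu The triangles have area bounded below, so such a leaf has $n\leq CA$ edges. By paragraph \ref{triang}, it is determined by its combinatorial triangulation up to $C^n$ choices. It remains to see that there are at most $C^nn^{2p}$ oriented triangulations of genus $p$ with $n$ edges.

Choose a spanning tree, then a spanning tree of the dual graph which does not cross it. There remain $2p$ edges which are neither in the first tree nor crossed by the second. Walking around the first tree lists the $2n$ half-edges, each being of one of these three kinds: at most $3^{2n}$ possibilities. Those of the first tree are paired without crossings: at most $4^n$ possibilities. Those of the $2p$ remaining edges are paired in at most $(4p)^{2p}\leq(2n)^{2p}$ ways. Cutting along these two families gives a disc, in which the other edges are disjoint chords: at most $4^n$ possibilities.\bull

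\subsection{Lower bound}

\begin{proposition}\label{lower}
Let $\Sigma$ be a closed $k$-surface. For $n$ large there are a set ${\cal L}_n$ of at least $e^{-O(n)}(n!)^{-\chi(\Sigma)}$ closed $k$-surfaces, and integers $q_L\geq1$, such that $q_L\delta_L/n\to\delta_\Sigma$ uniformly for $L\in{\cal L}_n$.
\end{proposition}

\preu Here constants may depend on $\Sigma$. Fix a triangle $(v_0,v_1,v_2)$ of $\Sigma$ and a lift $x_0\in K$ of $v_0$. By M\"uller and Puchta \cite{mp}, the number of subgroups $\Lambda$ of index $n$ in $\pi_1(\Sigma,v_0)$ is asymptotic to $2n\,(n!)^{-\chi(\Sigma)}$. Let $(\Sigma_\Lambda,y_\Lambda)$ be the corresponding pointed cover.

Fix another compact leaf, and let $4\eta$ be its distance to $\Sigma$ in $\cN$. Fix a connected finite cover $\Sigma'$ of that leaf, of area greater than $4C(\eta)$. Consider the $0$-pseudo-leaf $\Sigma_\Lambda\sqcup\Sigma'$. Lift our triangle at $y_\Lambda$, and pair its two other vertices with two vertices of $\Sigma'$. This is a pairing of defect $4$. We obtain a surface $Z_\Lambda$, which covers a closed $k$-surface $L_\Lambda$ with some degree $q_\Lambda$.

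Corollary \ref{limit} applies to any sequence of subgroups with index tending to infinity. Hence $q_\Lambda\delta_{L_\Lambda}/n\to\delta_\Sigma$ uniformly, and $Z_\Lambda$ has area $O(n)$. It remains to show that the fibres of $\Lambda\mapsto L_\Lambda$ have at most $e^{O(n)}$ elements.

\medskip\noindent{\bf Step 1:} {\em the degrees $q_\Lambda$ are bounded.}

Let $G$ be given by proposition \ref{shadow}. It meets $\Sigma'$, so $L_\Lambda$ has a point at distance at least $3\eta$ from $\Sigma$. Around this point, $L_\Lambda$ contains a disc of area bounded below which stays at distance more than $\eta$ from $\Sigma$. The preimage of this disc in $Z_\Lambda$ has $q_\Lambda$ times its area, and misses $G\cap\Sigma_\Lambda$. But the complement of $G\cap\Sigma_\Lambda$ has area at most $4C(\eta)+e^{2\eta}\mathrm{area}(\Sigma')$. So $q_\Lambda\leq q$, with $q$ independent of $\Lambda$ and $n$.

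\medskip\noindent{\bf Step 2:} {\em given $L_\Lambda$, there are at most $e^{O(n)}$ possible $\G$-surfaces $Z_\Lambda$.}

The group $\pi_1(L_\Lambda)$ has $O(n)$ generators. So $L_\Lambda$ has at most $q\,(q!)^{O(n)}$ covers of degree at most $q$.

\medskip\noindent{\bf Step 3:} {\em given $Z_\Lambda$, there are $O(n)$ possible subgroups $\Lambda$.}

The lift $x_0$ determines a germ of chart at $v_0$, and one at $y_\Lambda$. Represent an element of $\pi_1(\Sigma,v_0)$ by a loop avoiding the discs of radius $2r_1$ at $v_1$ and $v_2$, and develop it into $\cpi$ from this germ. The element lies in $\Lambda$ exactly when the path in $Z_\Lambda$ with the same development, starting from the germ at $y_\Lambda$, is closed. So $\Lambda$ is determined by $Z_\Lambda$, the point $y_\Lambda$ and the germ.

Choosing the germ amounts to choosing a lift of $\sigma(y_\Lambda)$ to $\cM$. By proposition \ref{shadow} $(i)$, this lift lies in the compact set
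$$
\{x\in\cM\ /\ \Phi(x)=\Phi(x_0),\ d(x,x_0)\leq C\}.
$$
Cover this set by the transversals of finitely many flow boxes which inject in $\cN$. Since $Z_\Lambda$ has area $O(n)$, it crosses each of them $O(n)$ times. This leaves $O(n)$ choices for the point and the germ.\bull

\section{Conclusion}\label{conclu}

\subsection{Proof of theorem \ref{main}}

For an oriented hyperbolic manifold, $(i)$ follows from proposition \ref{pseudo} and corollary \ref{limit}. Paragraph \ref{reduc} gives the general case.

We deduce $(ii)$ by the Baire argument of \cite{sig}. The extreme points of $\cT$ form a $G_\delta$. It is dense by $(i)$, since each $\delta_L$ is ergodic.

Let $(O_j)$ be a countable basis of nonempty open sets of $\cN$. The set $\{\hat\mu(O_j)>0\}$ is open. It is dense, because by theorem \ref{lam} we may add to any measure a small multiple of a compact leaf meeting $O_j$.

Finally, let $F$ be the set of tubes or one of the countably many compact leaves. Since $F$ is closed, $\{\hat\mu(F)=0\}$ is a $G_\delta$. It contains the measures of all closed k-surfaces but at most one. It is therefore dense, as $\cT$ has no isolated point. The intersection of all these sets is a dense $G_\delta$.\bull

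\subsection{Proof of theorem \ref{count}}

Use the isomorphism of paragraph \ref{reduc}. It preserves $\chi$ on compact leaves, hence on all transversal measures by theorem \ref{main} $(i)$. In the hyperbolic case, the Gauss and Codazzi equations give
\begin{equation}\label{gauss}
2\pi\kappa=(1-k)J .
\end{equation}
So for every metric $-\chi(\mu)\geq0$, with equality exactly when $\mu$ is carried by tubes. By compactness of $\cT_f$, the area of a compact leaf in the hyperbolic model is at most a constant times $A_f$.

Let $\cU$ be any nonempty subset of $\cT_f$, and $h=\sup_\cU(-\chi)$. The genus $p$ of a leaf counted by $n_f(A,\cU)$ satisfies $2p\leq2+hA$. Proposition \ref{upper} gives
\begin{equation}\label{up}
\log n_f(A,\cU)\leq hA\log A+O(A).
\end{equation}

Now let $\cU$ be open and $\delta>0$. By theorem \ref{main} $(i)$, there is a closed $k$-surface $\Sigma$ with $\delta_\Sigma/A_f(\Sigma)\in\cU$ and $-\chi(\Sigma)/A_f(\Sigma)>h-\delta$. Let $n$ be the integer part of $A/((1+\delta)A_f(\Sigma))$. For $A$ large, all the leaves of the set ${\cal L}_n$ of proposition \ref{lower} are counted by $n_f(A,\cU)$. Hence
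$$
\liminf_{A\to\infty}\frac{\log n_f(A,\cU)}{A\log A}\geq\frac{h-\delta}{1+\delta},
$$
and we let $\delta$ tend to $0$.\bull

\subsection{Proof of theorem \ref{equi}}

\subsubsection{Concentration}
Outside an open neighbourhood of $\cF_f$, the maximum of $-\chi$ on $\cT_f$ is less than $h_f$. By (\ref{up}) and theorem \ref{count}, the proportion of closed $k$-surfaces lying there tends to $0$. Hence $-\chi(\mu_{f,A})\to h_f$, which is $(i)$. In particular $\mu_{f,A}$ converges whenever $\cF_f$ is a point.

\subsubsection{Prescribed and generic limits}
The arguments of this paragraph come from ergodic optimisation; see Jenkinson \cite{jen} and Morris \cite{morris}.

\begin{lemma}\label{affine}
Every continuous affine function $\ell$ on $\cT$ has the form $\mu\mapsto\hat\mu(f)$ with $f$ continuous. If $\ell>0$, one may take $f>0$.
\end{lemma}

\preu The span $E$ of the measures $\hat\mu$ consists of the signed measures which are, in each flow box, a transversal measure times the area of plaques. It is weakly closed. By Jordan decomposition, its unit ball is the image of the compact set $\cT\times\cT\times[0,1]$ under $(\mu,\mu',t)\mapsto t\hat\mu-(1-t)\hat\mu'$. The linear extension of $\ell$ is thus weakly continuous on this ball. By the Krein-\v Smulian theorem, it is given by a continuous function $f$.

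Suppose that no function $f+f'$, with $f'$ annihilated by $E$, is positive. The Hahn-Banach theorem then gives a probability measure which annihilates all these $f'$ and gives $f$ a nonpositive integral. It lies in $E$, hence comes from $\cT$. So $\ell$ is not positive.\bull

In a metrisable Choquet simplex, every extreme point is the only zero of some nonnegative continuous affine function \cite{davies}. So for each ergodic $\mu_0\in\cT$ there is a continuous function $\zeta$ with $\hat\mu_0(\zeta)=0$, and $\hat\mu(\zeta)>0$ for all other $\mu\in\cT$. We say that $\zeta$ {\it exposes} $\mu_0$.

If $\mu_0$ is not carried by tubes, then $-\chi(\mu)+\hat\mu(\zeta)$ is positive on $\cT$. By lemma \ref{affine}, it equals $A_f(\mu)$ for some $f>0$. Then $-\chi\leq A_f$, with equality only at multiples of $\mu_0$. This proves $(ii)$.

For $(iii)$, regard $\cF_f$ as a subset of $\cT$ by rescaling. We first show that, for a dense set of $f$, it is a single measure of full support. Put $\Pi(\phi)=\max_{\mu\in\cT}\hat\mu(\phi)$. This function is convex and 1-Lipschitz, and its subgradients at $\phi$ are the maximising measures.

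Given $f$, let $\phi=\kappa-h_ff$, so that $\Pi(\phi)=0$. Let $\delta>0$. By theorem \ref{main}, there is an ergodic $\mu_0\in\cT$ of full support with $\hat\mu_0(\phi)>-\delta$. Thus $\hat\mu_0$ is a $\delta$-subgradient of $\Pi$ at $\phi$. The Br\o ndsted-Rockafellar theorem \cite{br} gives a function $\phi'$, and a measure $\mu_1\in\cT$ maximising $\phi'$, such that
$$
\|\phi'-\phi\|_\infty\leq\delta,\qquad\|\hat\mu_1-\hat\mu_0\|\leq1 .
$$
These two probability measures are not mutually singular. Since $\mu_0$ is ergodic, their infimum is $t\mu_0$ with $t>0$. Hence $\mu_0$ also maximises $\phi'$.

Let $\zeta$ expose $\mu_0$, with $\|\zeta\|_\infty\leq\delta$, and define $f'$ by
$$
\kappa-h_ff'=\phi'-\Pi(\phi')-\zeta .
$$
Then $\|f'-f\|_\infty\leq3\delta/h_f$, so $f'>0$ for small $\delta$. On $\cT$ we have $-\chi\leq h_fA_{f'}$, with equality only at $\mu_0$. Thus $\cF_{f'}=\{\mu_0\}$, as required.

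The compact set $\cF_f$ depends upper semicontinuously on $f$. So the set of $f$ for which $\cF_f$ has diameter less than $1/j$ and lies in $\{\hat\mu(O_j)>0\}$ is open. We have just seen that it is dense. For $f$ in all these sets, $\cF_f$ is a single measure of full support. It is a face, so this measure is ergodic. This proves $(iii)$.

\subsubsection{The $H$-area in constant curvature}
On $k$-surfaces $f=HJ\geq\sqrt k\,J$, with equality exactly at umbilical points. On tubes $f>0=J$. By (\ref{gauss}),
$$
-\chi(\mu)\leq\frac{1-k}{2\pi\sqrt k}\,A_f(\mu),
$$
with equality exactly when the support of $\mu$ consists of totally umbilical leaves. These are the surfaces equidistant to totally geodesic planes. The transversal measures they carry correspond to the finite $PSL(2,\mathbb R)$-invariant measures on $\G\backslash PSL(2,\mathbb C)$. The Haar measure is one of them, which gives the value of $h_f$ and the face $\cF_f$. By Ratner's theorem \cite{ratner}, any other ergodic one comes from a closed totally geodesic surface. Together with $(i)$, this proves $(iv)$.\bull

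\end{document}
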